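\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\cc}{\mathbf c}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
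\numberwithin{equation}{section}

\begin{document}

\title[Quasi-lisse affine vertex algebras and Slodowy slices]{The category $\mathcal O$ of quasi-lisse affine vertex algebras and Slodowy slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the principal block of the category $\mathcal O$ for every quasi-lisse simple affine vertex algebra $L_k(\g)$ of non-critical level. The level defines a distinguished nilpotent element $e$ of a dual Lie algebra. We prove that the block is Koszul dual to the noncommutative Springer resolution of the Slodowy slice at $e$, taken equivariantly for the component group $Z$ of $e$.

It follows that the self-extension algebra of the vacuum module is the ring of $Z$--invariant functions on the nilpotent Slodowy slice. Moreover, projective modules in the block are injective, and its irreducible ordinary modules correspond to the irreducible representations of $Z$. For $L_k(D_4)$ with $k=-6+\frac4{2m+1}$ we obtain the Kleinian singularity of type $D_4$.
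\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra and $k\ne -h^\vee$. The simple affine vertex algebra $L_k=L_k(\g)$ is quasi-lisse when its associated variety lies in the nilpotent cone \cite{AK}. The classical examples occur at admissible levels, where the category $\OO$ is semisimple \cite{AM,Ar}. Non-admissible examples arise from $4d$ $N=2$ superconformal field theories. The following is known about them.
\begin{itemize}
\item In several cases the irreducible modules in the category $\OO$ have been computed from explicit singular vectors. There are $5$ for $L_{-2}(D_4)$ by O.~Per\v se \cite{P}, and $405$ for $L_{-14/3}(D_4)$ by D.~Adamovi\'c and I.~Vukorepa \cite{AV}. For $L_{-2}(G_2)$ see \cite{ADFLM}.
\item All quasi-lisse levels were recently found by D.~Adamovi\'c, X.~Dai and K.~Sun \cite{ADS}.
\item For simply-laced $\g$ and integer $k$, P.~Shan, W.~Yan and Q.~Zhao attached to $k$ a nilpotent orbit and a Kazhdan--Lusztig left cell. They conjectured that this cell parametrizes irreducible modules \cite{SYZ1,SYZ2}.
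\end{itemize}
At non-admissible levels the irreducible modules have extensions, so a list of them does not describe the representation theory. In this paper we describe the principal block as an abelian category, in all types and at all quasi-lisse levels. The other blocks are not treated.

If $L_k$ is quasi-lisse, then $k+h^\vee=p/q$ with coprime positive integers $p,q$ (cf. \cite{GK}). Let $\W$ be the integral Weyl group of $k\Lambda_0$, let $\xi$ be the dominant weight in $\W\cdot k\Lambda_0$, and let $w_\xi$ be the longest element of its stabilizer. The \emph{principal block} $\OO_0(L_k)$ is the category of weak $L_k$--modules of finite length with composition factors $L(\mu)$, $\mu\in\W\cdot k\Lambda_0$. Logarithmic modules are included: neither $L(0)$ nor the Cartan subalgebra is required to act semisimply.

Let $r$ be the lacing number of $\g$. Let $\check\g$ be the Langlands dual of $\g$ if $(q,r)=1$, and $\check\g=\g$ otherwise. Denote by $\check G$ its adjoint group and by $\N$ its nilpotent cone. Lusztig's bijection \cite{L2} assigns to the two-sided cell of $w_\xi$ the orbit of an element $e\in\N$. For simply-laced $\g$ it is the dense orbit in $\{x\in\N \mid (\operatorname{ad}x)^{2p}=0\}$, by \cite[Theorem 4.2.1]{SYZ1}.

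Complete $e$ to an $\mathfrak{sl}_2$--triple $(e,h,f)$, with centralizer $Z\subset\check G$. Let $S=e+\check\g^f$ be the Slodowy slice, and let $\widetilde S\to S\cap\N$ be the Springer resolution, with central fibre $\mathcal B_e$. R.~Bezrukavnikov and I.~Mirkovi\'c \cite{BM} constructed a tilting bundle $\E$ on $\widetilde S$. The Koszul algebra $A=\End(\E)^{op}$ is called the noncommutative Springer resolution.

\begin{theorem}\label{main}
Assume that $L_k$ is quasi-lisse. Then $e$ is distinguished, so $Z$ is finite, and the following hold.
\begin{itemize}
\item[(1)] $\OO_0(L_k)$ is equivalent to the category of finite-dimensional modules over the Koszul dual of $A\rtimes Z$.
\item[(2)] There is a bijection $L\mapsto\E_L$ from the irreducible objects of $\OO_0(L_k)$ to the indecomposable $Z$--equivariant summands of $\E\otimes\C[Z]$, and there are graded isomorphisms
$$\Ext^\bullet_{\OO_0(L_k)}(L,L')\cong\Hom_{\widetilde S}(\E_L,\E_{L'})^Z$$
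compatible with composition.
\item[(3)] The ordinary irreducible objects correspond to the bundles $\OO_{\widetilde S}\otimes\pi$, $\pi\in\operatorname{Irr}Z$. The vacuum module corresponds to $\OO_{\widetilde S}$.
\end{itemize}
\end{theorem}

K.~Costello, T.~Creutzig and D.~Gaiotto \cite{CCG} proposed, for boundary vertex algebras of $3d$ gauge theories, that a branch of vacua can be recovered from the self-extensions of the vacuum module. In our setting the associated variety plays the role of the Higgs branch. The next theorem produces the counterpart of the Coulomb branch.

\begin{theorem}\label{coulomb}
Assume that $L_k$ is quasi-lisse.
\begin{itemize}
\item[(1)] $\Ext^\bullet_{\OO_0(L_k)}(L_k,L_k)\cong\C[S\cap\N]^Z$ as graded algebras, for the Kazhdan grading on the right.
\item[(2)] Every irreducible object of $\OO_0(L_k)$ has a projective cover. It is also the injective hull, and its Loewy length is $2\dim\mathcal B_e+1$.
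\item[(3)] $\OO_0(L_k)$ is indecomposable. It is semisimple if and only if $k$ is admissible.
\end{itemize}
\end{theorem}

No formulas for singular vectors are used. The proof has three steps.
\begin{itemize}
\item We compare twisting functors with coinvariants. This shows that the vacuum defines a partial isometry in Lusztig's asymptotic ring (Proposition \ref{vacuum}). It also shows that the irreducible modules in the block form the left cell of $w_\xi$ (Theorem \ref{simples}), as expected from \cite{SYZ2}.
\item We identify the quotient of the affine Hecke category attached to this left cell with the Koszul dual of $A\rtimes Z$ (Theorem \ref{algebra}). For this we compare weights on the two sides of Bezrukavnikov's equivalence \cite{Be}.
\item We deduce that the maximal ideal of $V^k(\g)$ equals its square. Hence every extension of $L_k$--modules is an $L_k$--module.
\end{itemize}

The description of cells by bimodules over $A$ comes from \cite{Be,BL}. At the critical level, $A$ was related to highest weight modules in \cite{BLi}. An analogue of Theorem \ref{coulomb}(1) for certain tensor categories built from quantum groups was conjectured by V.~Ostrik and A.~Utiralova \cite{OU}.

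\section{Preliminaries}

Until the end of Section \ref{sec-simple} we assume only that $k+h^\vee=p/q>0$, unless stated otherwise.

\subsection{Affine vertex algebras}
Let $\hat\g=\g[t^{\pm1}]\oplus\C K=\hat\n_-\oplus(\h\oplus\C K)\oplus\hat\n_+$. Weights are taken for the Cartan subalgebra extended by the derivation $d$, and $\bar\mu$ is the restriction of $\mu$ to $\h$. We write $\Delta(\mu)$ for the Verma module and $L(\mu)$ for its irreducible quotient. Let $N$ be the maximal ideal of $V^k=V^k(\g)$.

The group $\W$ is generated by the reflections in the integral roots, that is, the real roots $\beta$ with $\langle k\Lambda_0,\beta^\vee\rangle\in\Z$. It is an affine Weyl group with simple reflections $s_0,\dots,s_\ell$, and $s_1,\dots,s_\ell$ generate the Weyl group $W$ of $\g$. We have $(\xi+\hat\rho\,|\,\beta)\ge0$ for all positive integral roots $\beta$. The stabilizer $W_\xi$ is a finite standard parabolic subgroup. Set $a=\ell(w_\xi)$.

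Let $X$ be the set of longest representatives of $\W/W_\xi$, and ${}^f\W$ the set of shortest representatives of $W\backslash\W$. For $x\in X$ put $L_x=L(x\cdot\xi)$. If $s$ is the simple reflection with root $\beta$, then
$$sx>x\iff\langle x(\xi+\hat\rho),\beta^\vee\rangle>0 .$$
In particular, $L_x$ is ordinary if and only if $x\in{}^f\W$. Define $x_0\in X\cap{}^f\W$ by $L_{x_0}=L_k$.

\subsection{Cells}\label{cells}
We use the following facts from \cite[Chapters 13--15, 18]{L1}. Let $h_{x,y,z}\in\Z_{\ge0}[v^{\pm1}]$ be the structure constants of the Kazhdan--Lusztig basis for $\W$, and let $\mathbf a$ be Lusztig's function. The exponents occurring in $h_{x,y,z}$ lie in $[-\mathbf a(z),\mathbf a(z)]$. If $h_{x,y,z}\ne0$, then $z\le_Rx$, $z\le_Ly$ and $\mathbf a(z)\ge\mathbf a(x)$.

The coefficient of $v^{\pm\mathbf a(z)}$ in $h_{x,y,z}$ is denoted by $\gamma_{x,y,z^{-1}}$. The asymptotic ring has the product $t_xt_y=\sum_z\gamma_{x,y,z^{-1}}t_z$. We have $\gamma_{x,y,z}=\gamma_{y,z,x}$, and $\gamma_{x,y,z}\ne0$ implies $x\sim_Ly^{-1}$. Each left cell contains a unique Duflo involution $\delta$. For $x\sim_L\delta$, the element $t_\delta$ occurs in $t_{x^{-1}}t_x$ with coefficient $1$, and $t_xt_\delta=t_x$. For all other $x$ we have $t_xt_\delta=0$.

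Let $\Gamma$ and $\cc$ be the left cell and the two-sided cell of $w_\xi$. Then
$$X=\{x\mid x\le_Lw_\xi\},\qquad \Gamma=X\cap\cc=\{x\in X\mid\mathbf a(x)\le a\}.$$
Every $t_x$, $x\in\cc$, occurs in some $t_yt_{z^{-1}}$ with $y,z\in\Gamma$. So $\cc$ is finite if $\Gamma$ is finite. Every two-sided cell meets ${}^f\W$ in a right cell \cite{LX}, and hence every left cell meets ${}^f\W$. Finally, $a=\dim\mathcal B_e$, and $\cc$ is finite if and only if $e$ is distinguished \cite[Theorems 4.8 and 8.1]{L2}.

\subsection{The category $\OO$ and the affine flag variety}
Let $H$ be the simply connected group dual to $\check G$, over the algebraic closure of a finite field $\mathbb F_{\mathsf q}$. Its affine root system is formed by the integral roots if $(q,r)=1$, and by the integral coroots otherwise. Let $I$ be an Iwahori subgroup, and let $\varpi:\Fl\to\Fl_\xi$ be the projection from the affine flag variety to the partial one of type $W_\xi$. We use $I$--equivariant sheaves with coefficients in $\overline{\mathbb Q}_l\cong\C$. Put $\D=D^b_I(\Fl)$ and $R=H_I^\bullet(\mathrm{pt})=\operatorname{Sym}\h$.

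Let $\IC_w$, $w\in\W$, and $\IC^\xi_x$, $x\in X$, be the intersection complexes on $\Fl$ and $\Fl_\xi$, so that $\varpi^*\IC_x^\xi[a]=\IC_x$. The graded multiplicity of $\IC_z^\xi$ in $\IC_w*\IC_y^\xi$ is $h_{w,y,z}$.

Let $\mathsf P$ be the category of finite sums of shifts of the $\IC_x^\xi$, with morphism spaces $\Hom^\bullet$. Morphisms between the $\IC_x^\xi$ have non-negative degrees, and in degree zero there are only multiples of identities. A $\mathsf P$--module is a contravariant linear functor $M$ from $\mathsf P$ to vector spaces. We abbreviate $M(x)=M(\IC_x^\xi)$.

Consider the block of $\xi$ in the category $\OO$ deformed over the completion $\widehat R$. It has indecomposable projectives $\widehat P_x$, $x\in X$. By the results of P.~Fiebig \cite{F1,F2} and T.~Braden and R.~MacPherson \cite{BMP} (see also \cite{SVV}), there are isomorphisms
\begin{equation}\label{fiebig}
\Hom(\widehat P_x,\widehat P_y)\cong\Hom^\bullet(\IC_x^\xi,\IC_y^\xi)\otimes_R\widehat R
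\end{equation}
compatible with composition. The Verma multiplicities of $\widehat P_x$ are the total dimensions of the stalks of $\IC_x^\xi$. The cited results also deform $K$ and $d$, and (\ref{fiebig}) follows by base change. They depend only on the lines spanned by the integral coroots, so they apply to $H$ in both cases.

Let $\OO_\xi$ be the undeformed block, in which we allow infinite-dimensional weight spaces, and let $P_x$ be its indecomposable projectives. Let $\mathcal L_\xi$ be the category of all smooth $\hat\g$--modules of level $k$ and finite length with composition factors $L_x$, $x\in X$.

\begin{proposition}\label{dictionary}
$\OO_\xi$ is equivalent to the category of $\mathsf P$--modules killed by $\h\subset R$. Here $L_x$ corresponds to the one-dimensional graded module supported at $x$. The category $\mathcal L_\xi$ is equivalent to the category of $\mathsf P$--modules with a finite filtration by these one-dimensional modules.
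\end{proposition}

\begin{proof}
On $M\in\mathcal L_\xi$, both $\h$ and $L(0)$ act locally finitely. Let $-d$ act as the semisimple part of $L(0)$, and let $\widehat R$ act through the nilpotent part of $\h$. This identifies $\mathcal L_\xi$ with the objects of finite length in the deformed block. Both assertions now follow from (\ref{fiebig}), by setting $M(x)=\Hom(\widehat P_x,M)$.
\end{proof}

We use these equivalences without further notice.

\subsection{The noncommutative Springer resolution}\label{ncsr}
In this subsection $e$ is distinguished. The Kazhdan action $t\cdot x=t^2\operatorname{Ad}(t^{-h})x$ contracts $S$ to $e$, and its weights on $\check\g^f$ are at least $4$. The variety $\widetilde S$ is smooth of dimension $2a$ and has a $Z$--invariant symplectic form. Moreover, $H^0(\widetilde S,\OO)=\C[S\cap\N]$.

The bundle $\E$ is the restriction of a tilting generator on the Springer resolution $\widetilde\N$, which has $\OO$ as a summand \cite{BM}. After changing the multiplicities of its summands, this generator is $\check G$--equivariant. We have $D^b\mathrm{Coh}(\widetilde S)\simeq D^b(A\text{-mod})$. The Kazhdan action lifts to $\E$ so that $A$ is Koszul, where degree means minus weight (\cite[\S\S5.3, 5.5, 6]{BM}; cf. \cite[Theorem 4.5]{BL}). The lifts of the indecomposable summands are unique up to a common shift, so we may assume that $Z$ preserves the grading.

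Let $A_0$ be the semisimple degree zero part of $A$. Let $D_\circ$ be the simple $A_0$--module attached to the summand $\OO$, with its natural $Z$--equivariant structure.

Put $\St=\widetilde\N\times^L_{\check\g}\widetilde\N$, and let $U$ be the open set $\check G\cdot S$. Let $\St_U$ and $\St_S$ be the base changes to $U$ and $S$. Through the tilting bundle, sheaves on these spaces are viewed as complexes of bimodules, and convolution on $\St_S$ becomes $\otimes_A^L$. We need the following results of Bezrukavnikov (\cite[Theorems 1, 2 and \S11]{Be}; see also \cite{BL}).
\begin{itemize}
\item[(B1)] There is a monoidal equivalence $\Phi:\D\to D^b\mathrm{Coh}^{\check G}(\St)$. It intertwines Frobenius with dilation by $\mathsf q^{\pm1}$.
\item[(B2)] The kernel $\D'$ of restriction to $\St_U$ is generated by the $\IC_w$ with $w\not\ge_{LR}\cc$.
\item[(B3)] The $\Phi(\IC_w)$ are the simple perverse bimodules. Thus, for $w\in\cc$, the restriction $\F_w$ of $\Phi(\IC_w)$ to $\St_U$ is a simple equivariant bimodule on the orbit of $e$, up to a shift independent of $w$. Its restriction to the slice is the same shift of a simple $Z$--equivariant $A_0$--bimodule $M_w$. Each such bimodule occurs exactly once.
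\item[(B4)] Iwahori--Whittaker averaging, which is non-zero on $\IC_w$ exactly for $w\in{}^f\W$, corresponds to convolution with $\OO_{\widetilde\N}$. Thus $w\in\cc$ lies in ${}^f\W$ if and only if $M_w$, as a left module, is a multiple of $D_\circ$.
\end{itemize}
We have interchanged left and right relative to \cite{Be}. Such a change can replace $\E$ by its dual, and $A$ by $A^{op}$. This does not affect our theorems, because Verdier duality is an anti-automorphism of $\mathsf P$ fixing each $\IC_x^\xi$.

\section{Twisting functors and coinvariants}

Let $E$ be a finite-dimensional $\g$--module, viewed as a $\hat\g$--module by evaluation at $t=1$. For a weight module $M$ and a weight $\mu$, both of level $k$, put
$$C_\mu(E,M)=\bigl((E\otimes M)/\hat\n_-(E\otimes M)\bigr)_{\bar\mu}.$$
This functor is right exact in $M$ and commutes with direct limits. By the PBW theorem,
\begin{equation}\label{coinv}
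C_\mu(E,\Delta(\nu))=E_{\bar\mu-\bar\nu},\qquad C_{k\Lambda_0}(E,V^k)=(E/\n_-E)_0 .
\end{equation}

We shall use Arkhipov's twisting functors (cf. \cite{AS,KM}) in the following form. Let $\alpha_i$ be a simple root of $\hat\g$, with reflection $r_i$ and subalgebra $\s=\langle e_i,h_i,f_i\rangle$. On weight $\s$--modules with locally nilpotent $e_i$, define a right exact functor $T_i$ by two rules.
\begin{itemize}
\item If the weights of $M$ are non-integral, $T_iM$ is $M[f_i^{-1}]/M$, twisted by the inner automorphism lifting $r_i$. This part of the category is semisimple, and $T_i$ is an equivalence on it, taking $\Delta(n)$ to $\Delta(-n-2)$.
\item If $P$ is projective with integral weights, $T_iP$ is the smallest submodule of $P$ with integrable quotient.
\end{itemize}
For an integrable $\s$--module $Y$ there is a natural isomorphism
\begin{equation}\label{tensor}
T_i(Y\otimes M)\cong Y\otimes T_iM,
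\end{equation}
compatible with tensor products in $Y$. In the first case this holds because $f_i$ is invertible on $Y\otimes M[f_i^{-1}]$. In the second case $Y\otimes P$ is projective, and its largest integrable quotient is $Y\otimes(P/T_iP)$.

If $M$ is a $\hat\g$--module, we apply $T_i$ to the action map $\hat\g\otimes M\to M$. By (\ref{tensor}) this makes $T_iM$ a $\hat\g$--module, and the action of $d$ is carried along in the same way. When $\alpha_i$ is non-integral for a block, we obtain an equivalence of blocks taking $L(\mu)$ to $L(r_i\cdot\mu)$.

Now let $s$ be a simple reflection of $\W$, with root $\beta$. If $\beta$ is not a simple root of $\hat\g$, choose $j$ with $(\beta|\alpha_j)>0$. Then $\alpha_j$ is non-integral, and $r_j\beta$ is a simple integral root of smaller height for the new block. Repeating this, we get a composition $T$ of non-integral twists which moves $\beta$ to some $\alpha_i$. Define
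$$T_s=T^{-1}T_iT:\OO_\xi\to\OO_\xi .$$

If the character of $M$ is a finite combination of Verma characters, we write $[M]\in\Z[\W\cdot\xi]$ for that combination.

\begin{lemma}\label{twist}
\begin{itemize}
\item[(1)] $T_s$ takes $L_k$--modules to $L_k$--modules.
\item[(2)] If $\mu\in\W\cdot\xi$ and $\langle\mu+\hat\rho,\beta^\vee\rangle\ge0$, then $C_\mu(E,T_sM)\cong C_{s\cdot\mu}(E,M)$.
\item[(3)] $T_sP_x$ is naturally the submodule of $P_x$ generated by the spaces $P_x(y)$ with $sy<y$. Moreover, $[T_sP_x]=s[P_x]$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove the corresponding statements for the functors $T_i$. Let $\mathfrak p$ be the minimal parabolic subalgebra containing $\s$, and let $\mathfrak u_\pm$ be its nilradical and the opposite nilradical.

(3) Each indecomposable projective is a summand of a module induced from a $\mathfrak p$--module $Y\otimes P$. Here $Y$ is a finite-dimensional truncation of $U(\mathfrak u_+)$, and $P$ is projective over $\s$. So it is projective over $\s$, and $T_i$ gives its smallest submodule with $\s$--integrable quotient. Under $T$, the integrable irreducibles are the $L_y$ with $sy>y$. The character formula is immediate for indecomposable projective $\s$--modules. It follows for $\hat\g$ because the character of $U(\mathfrak u_-)$ is $r_i$--invariant.

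(1) The modes of the elements of $N$ span an integrable $\s$--module $Y$. Their action on $T_iM$ is obtained by applying $T_i$ to $Y\otimes M\to M$. This is clear for localizations and for the submodules $T_iP\subset P$, and it follows in general by right exactness. So $Y$ kills $T_iM$ if it kills $M$. The converse holds when $T_i$ is an equivalence.

(2) For $\s$--modules $Q$ and $n\notin\{-2,-3,\dots\}$ there is a natural isomorphism
\begin{equation}\label{sl2}
(T_iQ/f_iT_iQ)_n\cong(Q/f_iQ)_{-n-2}.
\end{equation}
This is clear for non-integral $n$ and for $n=-1$. For $n\in\Z_{\ge0}$ both sides are right exact and commute with sums. Both are one-dimensional on the projective cover of $L(-n-2)$ and zero on all other indecomposable projectives. So they are isomorphic.

Take $Q=\coker(\mathfrak u_-\otimes E\otimes M\to E\otimes M)$. By (\ref{tensor}), $T_iQ$ is the same cokernel for $T_iM$. Now (\ref{sl2}) gives $C_\mu(E,T_iM)\cong C_{r_i\cdot\mu}(E,M)$ whenever $\langle\mu+\hat\rho,\alpha_i^\vee\rangle\notin\Z_{<0}$.
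\end{proof}

For a $\mathsf P$--module $M$ put $\theta_wM=M(\IC_w*-)$. The canonical morphisms $\IC_s\to\IC_1[1]$ and $\IC_1\to\IC_s[1]$ give maps $\eta:M\to\theta_sM$ and $\epsilon:\theta_sM\to M$.

\begin{lemma}\label{compare}
For $M\in\OO_\xi$ there is a natural isomorphism $T_sM\cong\coker\eta$.
\end{lemma}

\begin{proof}
Both functors are right exact and commute with sums, so we may take $M=P_x$. The composition $\epsilon\eta$ is the action of an element of $\h\subset R$, hence zero. Thus $\epsilon$ induces a natural map $\coker\eta\to M$.

If $sy<y$, both canonical morphisms split after convolution with $\IC_y^\xi$. So $\epsilon$ is surjective and $\eta$ is injective at such $y$. By Lemma \ref{twist}(3), the image of $\epsilon$ contains $T_sM$. Also, $T(\ker\eta)$ is an $\s$--integrable submodule of a module with a Verma flag. Hence $\ker\eta=0$.

Declare the Verma characters orthonormal, so that $\dim M(y)=([P_y],[M])$. The map $\IC^\xi_y\mapsto[P_y]$ turns convolution with $\IC_s$ into $1+s$. Therefore
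$$\dim(\coker\eta)(y)=(s[P_y],[M])=([P_y],s[M])=\dim(T_sM)(y).$$
It follows that $\coker\eta\to M$ is injective with image $T_sM$.
\end{proof}

For a reduced expression $w=s_{j_n}\cdots s_{j_1}$ put $\mathbb T_w=T_{s_{j_1}}\cdots T_{s_{j_n}}$.

\begin{proposition}\label{Tw}
Let $M\in\OO_\xi$ and $w\in\W$.
\begin{itemize}
\item[(1)] $C_\xi(E,\mathbb T_wM)\cong C_{w\cdot\xi}(E,M)$.
\item[(2)] There is an exact sequence $\bigoplus_j\theta_{z_j}M\to\theta_wM\to\mathbb T_wM\to0$, in which the first map is induced by morphisms $\IC_w\to\IC_{z_j}[1]$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\xi$ is dominant and the expression is reduced, Lemma \ref{twist}(2) applies at each step. This gives (1).

Let $K^\bullet$ be the Rouquier complex of $w$, that is, the convolution of the two-term complexes $\IC_s\to\IC_1[1]$ along the reduced expression. By Lemma \ref{compare}, $\mathbb T_wM$ is the cokernel of $M(K^1*-)\to M(K^0*-)$. Up to homotopy, $K^0=\IC_w$ and $K^1$ is a sum of objects $\IC_z[1]$, by \cite[Theorem 6.9]{EW}. This gives (2).
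\end{proof}

\section{Irreducible modules in the principal block}\label{sec-simple}

The next lemma is an affine version of the minimal $K$--type argument for Harish-Chandra bimodules (cf. \cite{BG}).

\begin{lemma}\label{ktype}
Assume that $y,y^{-1}\in X$, and put $\mu=y\cdot\xi$. Let $E$ be the irreducible finite-dimensional $\g$--module with extremal weight $\bar\xi-\bar\mu$. Then $C_\xi(E,L_y)\ne0$.
\end{lemma}

\begin{proof}
By (\ref{coinv}), $C_\xi(E,\Delta(\mu))\neq0$. So it suffices to show that $C_\xi(E,-)$ kills the maximal submodule of $\Delta(\mu)$. That submodule has an exhaustive increasing filtration whose quotients are highest weight modules. Let $\nu$ be one of their highest weights.

By \cite{KK}, $\nu$ is obtained from $\mu$ by a non-empty chain of reflections, each of which subtracts a positive multiple of a positive integral root. The first root $\beta$ satisfies $(\mu+\hat\rho\,|\,\beta)>0$. Since $y^{-1}\in X$, it is not a root of $W_\xi$. Hence $(\xi+\hat\rho\,|\,\mu-\nu)>0$. The weights $\xi+\hat\rho$, $\mu+\hat\rho$, $\nu+\hat\rho$ have the same level and the same norm, so
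$$|\bar\xi-\bar\nu|^2=|\bar\xi-\bar\mu|^2+2(\xi+\hat\rho\,|\,\mu-\nu)>|\bar\xi-\bar\mu|^2 .$$
Thus $\bar\xi-\bar\nu$ is not a weight of $E$, and $C_\xi(E,\Delta(\nu))=0$.
\end{proof}

The following property of the vacuum is the reason why the whole group $Z$ appears in Theorem \ref{main}, with no twist by a cocycle.

\begin{proposition}\label{vacuum}
We have $x_0\in\Gamma$ and $t_{x_0^{-1}}t_{x_0}=t_{w_\xi}$.
\end{proposition}

\begin{proof}
Suppose that $t_{y^{-1}}$ occurs in $t_{x_0^{-1}}t_{x_0}$. Then $\gamma_{x_0,y,x_0^{-1}}\ne0$. So $y\sim_Lx_0\sim_Ly^{-1}$, and in particular $y,y^{-1}\in X$.

Place $L_k=L_{x_0}$ in degree zero. For every $w$, the $\mathsf P$--module $\theta_wL_k$ is graded, and its value at $y$ has graded dimension $h_{w,y,x_0}$. So it lives in degrees $\ge-\mathbf a(x_0)$. The part of $\theta_{x_0}L_k$ of degree $-\mathbf a(x_0)$ is a semisimple quotient containing $L_y$. The first map in Proposition \ref{Tw}(2) raises degrees by one, so this part is a quotient of $\mathbb T_{x_0}L_k$. Hence $\mathbb T_{x_0}L_k$ surjects onto $L_y$.

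Take $E$ as in Lemma \ref{ktype}. Then
$$C_{k\Lambda_0}(E,L_k)\cong C_\xi(E,\mathbb T_{x_0}L_k)\ne0 .$$
Since $L_k$ is a quotient of $V^k$, formula (\ref{coinv}) shows that $E$ is trivial. So $y\cdot\xi$ and $\xi$ agree on $\h$. They have the same Casimir eigenvalue and a non-critical level, so they are equal. Thus $y=w_\xi$.

On the other hand, the Duflo involution in the left cell of $x_0$ occurs in $t_{x_0^{-1}}t_{x_0}$ with coefficient $1$. It must therefore be $w_\xi$, and both assertions follow.
\end{proof}

\begin{theorem}\label{simples}
For $x\in X$, the module $L_x$ is an $L_k$--module if and only if $x\in\Gamma$.
\end{theorem}

\begin{proof}
Let $\Sigma\subset X$ be the set of $x$ for which $L_x$ is an $L_k$--module. Suppose that $x\in\Sigma$, $y\in X\setminus\{x\}$, and $h_{s,y,x}\neq0$ for a simple reflection $s$. Then $(\theta_sL_x)(y)\ne0$, so $L_y$ is a subquotient of $T_sL_x$ by Lemma \ref{compare}. Lemma \ref{twist}(1) gives $y\in\Sigma$. Hence $\Sigma$ is a union of left cells. It contains $x_0$, so it contains $\Gamma$.

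Any left cell in $\Sigma$ contains an element $z\in{}^f\W$. We must show that $z\in\Gamma$. Let $E$ be the top component of the ordinary module $L_z$. For homogeneous $b\in L_k$, let $o(b)$ be its degree preserving mode. On $E$ we have
$$o(u(-n)b)=(-1)^{n-1}o(b)\,u(0)\qquad(u\in\g,\ n\ge1).$$
So the surjective $\g$--homomorphism
$$E\otimes L_k\to E,\qquad m\otimes b\mapsto(-1)^{\operatorname{wt}b}\,o(b)m,$$
vanishes on $t^{-1}\g[t^{-1}](E\otimes L_k)$. Composing it with $E\to E/\n_-E$, we get $C_{z\cdot\xi}(E,L_k)\ne0$.

By Proposition \ref{Tw}, $\mathbb T_zL_k\ne0$, and then $\theta_zL_k\ne0$. Thus $h_{z,y,x_0}\ne0$ for some $y$. It follows that $\mathbf a(z)\le\mathbf a(x_0)=a$, so $z\in\Gamma$.
\end{proof}

\begin{corollary}\label{dist}
If $L_k$ is quasi-lisse, then $\cc$ is finite and $e$ is distinguished.
\end{corollary}

\begin{proof}
Zhu's algebra of $L_k$ is a quotient of $U(\g)$, and its associated graded algebra is a quotient of Zhu's $C_2$--algebra. So its variety lies in the nilpotent cone, and the center of $U(\g)$ has finite-dimensional image in it. Hence $L_k$ has finitely many irreducible highest weight modules. By Theorem \ref{simples}, $\Gamma$ is finite. Now apply Subsection \ref{cells}.
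\end{proof}

\section{The algebra of the left cell}

From now on $e$ is distinguished.

\subsection{The two-sided cell}
Denote by $\overline{\Hom}{}^\bullet$ the quotient of $\Hom^\bullet$ by the morphisms which factor through sums of shifts of the $\IC_w$, $w\not\ge_{LR}\cc$.

\begin{proposition}\label{twosided}
For $x,y\in\cc$, restriction to the slice induces an isomorphism
$$\overline{\Hom}{}^{\,n}(\IC_x,\IC_y)\cong\Ext^n_{A\otimes_\C A^{op}}(M_x,M_y)^Z .$$
\end{proposition}

\begin{proof}
If $a=0$, then $\cc=\{1\}$ and $\widetilde S$ is a point. The simple roots in $\End^\bullet(\IC_1)=R$ factor through the $\IC_s$, so both sides are $\C$, in degree zero. Assume that $a>0$. By (B1), (B2) and localization of coherent sheaves,
\begin{equation}\label{quot}
\Hom^n_{\D/\D'}(\IC_x,\IC_y)=\Ext^n_{\St_U/\check G}(\F_x,\F_y).
\end{equation}
We identify both sides of the proposition with the part of weight $n$ in this space.

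\smallskip
\emph{Step 1. The Frobenius weights on the left side of (\ref{quot}) are $\ge n$, and the part of weight $n$ is $\overline{\Hom}{}^{\,n}(\IC_x,\IC_y)$.}

Normalize all $\IC_w$ to have weight zero. They are pointwise pure, so $\Hom^m$ between any two of them has weight $m$. By \cite{Dr}, morphisms in $\D/\D'$ are computed by the total complex with columns
$$\bigoplus R\Hom(K_j,\IC_y)\otimes R\Hom(K_{j-1},K_j)\otimes\dots\otimes R\Hom(\IC_x,K_1)[j].$$
Here the $K_i$ run over the $\IC_w$ in $\D'$, and the column $j=0$ is $R\Hom(\IC_x,\IC_y)$. The cohomology of column $j$ in total degree $n$ has weight $n+j$. So the spectral sequence has no differentials after the first. Its part of weight $n$ in degree $n$ is the cokernel of the composition map from column $1$ to column $0$, as claimed.

\smallskip
\emph{Step 2. Weights on the coherent side.}

Let $t\in\mathbb G_m$ act on $\check\g$ by $t^2$. The stabilizer of $e$ in $\check G\times\mathbb G_m$ is $(Z\times\mathbb G_m)\ltimes U_e$, where $U_e$ is unipotent and $\mathbb G_m$ acts on $S$ by the Kazhdan action. Give each $\F_z$, $z\in\cc$, the $\mathbb G_m$--equivariant structure for which $M_z$ has weight zero. Restriction to the slice, and direct image under $i:\St_S\to\widetilde S\times\widetilde S$, give maps
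\begin{equation}\label{three}
\Ext^n_{\St_U/\check G}(\F_x,\F_y)\to\Ext^n_{\St_S/Z}(\F_x,\F_y)\to\Ext^n_{A\otimes A^{op}}(M_x,M_y)^Z .
\end{equation}
The last space has weight $n$, because $A$ is Koszul. We claim that the first two have weights $\ge n$, and that both maps are bijective in weight $n$. All three spaces vanish for $n<0$. We use induction on $n$, for all $x,y$ at once.

Consider the second map, before taking $Z$--invariants. The derived scheme $\St_S$ is the zero locus of the difference map $\widetilde S\times\widetilde S\to\check\g^f$. So the fibre $\mathcal K$ of $i^*i_*\F_x\to\F_x$ has a finite filtration with quotients $\F_x\otimes\Lambda^j(\check\g^f)^*[j]$, $j\ge1$. By adjunction, our map fits into an exact sequence with $\Ext^{n-1}(\mathcal K,\F_y)$ on its left and $\Ext^n(\mathcal K,\F_y)$ on its right. For $m\le n$, the space $\Ext^m(\mathcal K,\F_y)$ is built from subquotients of
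$$\Lambda^j\check\g^f\otimes\Ext_{\St_S}^{m-j}(\F_x,\F_y),\qquad j\ge1.$$
By induction its weights are at least $4j+m-j\ge m+3$. So both outer terms have weights $>n$. This proves the claim for the second map.

For the first map, consider $\phi:\check G\times^ZS\to U$. It is affine, smooth and surjective, so $\mathcal Q=\phi_*\OO/\OO$ is flat over $U$. By the projection formula, our map fits into an exact sequence with $\Ext^{n-1}(\F_x,\F_y\otimes\mathcal Q)$ on its left and $\Ext^n(\F_x,\F_y\otimes\mathcal Q)$ on its right.

Since $S$ meets the orbit of $e$ only in $e$, the fibre of $\mathcal Q$ at $e$ is $\C[U_e]/\C$. Its weights are at least $2$, because $e$ is even. Its increasing filtration by weight is $U_e$--stable, with trivial action on the quotients. By (B3), $\F_y\otimes\mathcal Q$ therefore has an exhaustive filtration whose quotients are objects $\F_z$, $z\in\cc$, with weight raised by at least $2$.

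By induction, the left term has weights $\ge n+1$. So the first space in (\ref{three}) has weights $\ge n$, for all $x,y$. Then the right term has weights $\ge n+2$. The claim follows.

\smallskip
\emph{Step 3. Comparison.}

The automorphisms of $\F_z$ are scalars. So by (B1) there are a sign $\varepsilon$ and numbers $\lambda_z\in\C^\times$ such that Frobenius acts on the part of (\ref{quot}) of $\mathbb G_m$--weight $m$ by $\lambda_y\lambda_x^{-1}\mathsf q^{\varepsilon m/2}$. For $x=y$ and $n=4a$, the last space in (\ref{three}) is non-zero by Serre duality. Steps 1 and 2 then force $\varepsilon=1$.

If $|\lambda_x|=|\lambda_y|$, the two notions of weight agree, and we are done. Suppose that $|\lambda_y|>|\lambda_x|$. Then all Frobenius weights on (\ref{quot}) exceed $n$, so $\overline{\Hom}{}^\bullet(\IC_x,\IC_y)=0$. A non-zero class in $\Ext^n(M_y,M_x)^Z$ would give a Frobenius weight less than $n$, so $\Ext^\bullet(M_y,M_x)^Z=0$. By Verdier duality and Serre duality, both sides of the proposition vanish for both orders of $x,y$.
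\end{proof}

We also recall why (B3) categorifies the asymptotic ring (cf. \cite{BL}).

\begin{lemma}\label{J}
For $x,y\in\cc$ we have $M_x\otimes_{A_0}M_y\cong\bigoplus_{z\in\cc}M_z^{\oplus\gamma_{x,y,z^{-1}}}$.
\end{lemma}

\begin{proof}
Let $M_w[m]$ be the restriction of $\Phi(\IC_w)$ to the slice. Restriction is monoidal. So the multiplicity of $M_z$ in $\Tor^A_j(M_x,M_y)$ is the coefficient of $v^{m+j}$ in $h_{x,y,z}$. As $x,y,z$ run over $\cc$, the least $j$ that occurs is $0$, and the least exponent that occurs is $-a$. Hence $m=-a$. Now take $j=0$.
\end{proof}

\subsection{The left cell}
Let $\mathsf B$ be the quotient of $\mathsf P$ by the morphisms which factor through sums of shifts of the $\IC_y^\xi$, $y\in X\setminus\Gamma$. We regard it as the graded algebra $\bigoplus_{x,y\in\Gamma}\mathsf B(x,y)$.

\begin{theorem}\label{algebra}
There is a bijection $x\mapsto D_x$ from $\Gamma$ to the simple $A_0\rtimes Z$--modules, and an isomorphism of graded algebras
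$$\mathsf B\cong\bigoplus_{x,y\in\Gamma}\Ext_A^\bullet(D_x,D_y)^Z .$$
We have $D_{x_0}=D_\circ$, and $\Gamma\cap{}^f\W$ corresponds to the modules $D_\circ\otimes\pi$, $\pi\in\operatorname{Irr}Z$.
\end{theorem}

\begin{proof}
By (B4), $M_{x_0}=D_\circ\otimes F$ for an equivariant right $A_0$--module $F$. Put $F'=M_{x_0^{-1}}\otimes_{A_0}D_\circ$. Proposition \ref{vacuum} and Lemma \ref{J} give
$$M_{w_\xi}\cong F'\otimes F .$$
So $F$ and $F'$ are simple as equivariant modules. By Clifford theory, each of them is a multiple of the sum of one $Z$--orbit of simple $A_0$--modules. Since $t_{w_\xi}^2=t_{w_\xi}$, we have $\dim F\otimes_{A_0}F'=1$. Hence both orbits are single points and both multiplicities are $1$. That is, $F$ and $F'$ are simple $A_0$--modules.

An element $x\in\cc$ lies in $\Gamma$ if and only if $t_xt_{w_\xi}\ne0$. By Lemma \ref{J}, this means that $M_x=D_x\otimes F$ for a simple $A_0\rtimes Z$--module $D_x$. With (B3) and (B4), this gives the bijection and the last assertion of the theorem.

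The complex $\IC_{w_\xi}*\IC_{w_\xi}$ is a sum of $|W_\xi|$ shifts of $\IC_{w_\xi}$. So $\Tor_\bullet^A(F,F')$ is a trivial $Z$--module of dimension $|W_\xi|$. In particular $F'\cong F^*$ equivariantly. The dual space $C=\Ext_{A^{op}}^\bullet(F,F)$ is then also a trivial $Z$--module of dimension $|W_\xi|$. For $x,y\in\Gamma$, Proposition \ref{twosided} gives
\begin{equation}\label{first}
\overline{\Hom}{}^\bullet(\IC_x,\IC_y)\cong\Ext^\bullet_A(D_x,D_y)^Z\otimes C .
\end{equation}

We compute the same space on $\Fl_\xi$. Choose a homogeneous basis $b_1=1,b_2,\dots,b_{|W_\xi|}$ of $R=\End^\bullet(\IC_1)$ over $R^{W_\xi}$, and let it act on $\IC_y=\IC_y*\IC_1$. By the Leray--Hirsch theorem, it induces an isomorphism $\varpi_*\varpi^*\IC_y^\xi\cong\bigoplus_j\IC_y^\xi[-\deg b_j]$. The functors $\varpi^*$ and $\varpi_*$ preserve sums of shifts of intersection complexes indexed by elements $\not\ge_{LR}\cc$. So their adjunction descends to the quotients, and
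\begin{equation}\label{second}
\overline{\Hom}{}^\bullet(\IC_x,\IC_y)\cong\bigoplus_{j}\mathsf B(x,y)\,b_j .
\end{equation}

The functor $\varpi^*$, followed by (\ref{first}) and the augmentation $C\to\C$, gives maps
$$\Psi:\mathsf B(x,y)\to\Ext_A^\bullet(D_x,D_y)^Z$$
compatible with composition. Applying the augmentation amounts to forgetting the right $A$--module structure. After it is forgotten, $b_j$ acts on $M_y=M_y\otimes_A^LA$ through an element of $\Ext_A^{\deg b_j}(A,A)$. This group is zero for $j>1$. Hence $\Psi$ is surjective, by (\ref{second}). Since $\dim C=|W_\xi|$, formulas (\ref{first}) and (\ref{second}) show that its source and target have the same finite dimension. So $\Psi$ is an isomorphism.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{coulomb}}

Assume that $L_k$ is quasi-lisse. By Corollary \ref{dist}, the previous section applies. Let $\mathcal L_\Gamma\subset\mathcal L_\xi$ consist of the modules with composition factors $L_x$, $x\in\Gamma$. A $\mathsf P$--module vanishes outside $\Gamma$ exactly when it factors through $\mathsf B$. So Proposition \ref{dictionary} gives
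\begin{equation}\label{serre}
\mathcal L_\Gamma\simeq\mathsf B\text{-mod}.
\end{equation}
Here we use $\mathsf B\cong\mathsf B^{op}$, which follows from Verdier duality.

The algebra $A\rtimes Z$ is Koszul. By Theorem \ref{algebra}, $\mathsf B$ is the basic algebra of its Koszul dual. Let $\E_x$ be the equivariant bundle which corresponds to the graded projective cover of $D_x$. Koszul biduality \cite[Theorem 2.10.2]{BGS} gives isomorphisms
\begin{equation}\label{ext}
\Ext^\bullet_{\mathcal L_\Gamma}(L_x,L_y)\cong\Hom_{\widetilde S}(\E_x,\E_y)^Z,
\end{equation}
compatible with composition. We have $\E_{x_0}=\OO_{\widetilde S}$, and the ordinary modules correspond to the bundles $\OO_{\widetilde S}\otimes\pi$.

\begin{proposition}\label{square}
The ideal $N$ is spanned by the products $b_{(n)}b'$ with $b,b'\in N$, $n\in\Z$. Consequently, $\OO_0(L_k)=\mathcal L_\Gamma$.
\end{proposition}

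\begin{proof}
These products span a submodule $N^2\subset N$, and $N/N^2$ is an $L_k$--module in $\OO_\xi$. By Theorem \ref{simples}, its irreducible subquotients belong to the finite set $\{L_x\mid x\in\Gamma\}$. Its weight spaces are finite-dimensional, so it has finite length.

Suppose that $N/N^2\ne0$. Then it has an irreducible quotient $L_z$, which is ordinary. So a quotient of $V^k$ is a non-split extension of $L_k$ by $L_z$. By (\ref{ext}), $\Ext^1(L_k,L_z)$ is the degree one part of $(\C[S\cap\N]\otimes\pi)^Z$ for some $\pi$. This is zero, because the generators of $\C[S]$ have degree at least $4$. Hence $N=N^2$.

Let a $V^k$--module $M$ be an extension of two $L_k$--modules. The product of any two modes of elements of $N$ vanishes on $M$. By the Borcherds identity, $N^2$ acts by zero, so $M$ is an $L_k$--module. The equality $\OO_0(L_k)=\mathcal L_\Gamma$ now follows from Theorem \ref{simples}.
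\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Corollary \ref{dist}, Proposition \ref{square}, (\ref{serre}) and (\ref{ext}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{coulomb}]
Assertion (1) is the case $x=y=x_0$ of (\ref{ext}).

The modules $D_x$ correspond to complexes on $\widetilde S$ supported on the projective variety $\mathcal B_e$. The canonical bundle of $\widetilde S$ is $Z$--equivariantly trivial. So Serre duality and Theorem \ref{algebra} show that composition
$$\mathsf B^{2a-n}(y,x)\otimes\mathsf B^n(x,y)\to\mathsf B^{2a}(x,x)\cong\C$$
is a perfect pairing. Thus the projective cover of $L_x$ is its injective hull, and its top degree is $2a$. Since $\mathsf B$ is Koszul, the radical filtration is the filtration by degree. This proves (2).

The slice meets the regular orbit, whose points have unipotent centralizers in $\check G$. So $Z$ acts generically freely on $S\cap\N$, and $H^0(\widetilde S,\E_x)^Z\ne0$ for all $x$. By (\ref{ext}), the category is indecomposable. By (2), it is semisimple exactly when $W_\xi$ is trivial. This means that $p\ge h^\vee$ if $(q,r)=1$, and that $p$ is at least the Coxeter number otherwise. These are the admissible levels.
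\end{proof}

\section{Examples}

\subsection{Type $D_4$}
Let $k=-6+\frac4{2m+1}$, $m\ge0$. These are the levels considered in \cite{AV}, and all of them are quasi-lisse by \cite{ADS}. The values of $k\Lambda_0+\hat\rho$ on the simple integral coroots are $(-1,1,1,1,1)$, and those of $\xi+\hat\rho$ are $(1,1,0,1,1)$. Hence
$$w_\xi=s_2,\qquad\Gamma=\{s_2,\ s_0s_2,\ s_1s_2,\ s_3s_2,\ s_4s_2\}.$$
The corresponding highest weights restrict to $-\omega_2$, $0$, $-2\omega_1$, $-2\omega_3$, $-2\omega_4$. The element $e$ is subregular and $Z$ is trivial. So $S\cap\N$ is the Kleinian singularity of type $D_4$, and for every $m$
$$\Ext^\bullet_{\OO_0(L_k)}(L_k,L_k)\cong\C[x,y,z]/(z^2+x^2y+y^3),\qquad\deg x=\deg y=4,\quad\deg z=6 .$$

The group $\W$ has index $(2m+1)^4$ in the Weyl group of $\hat\g$. Non-integral twisting functors carry the five modules above to that many blocks. For $m=1$ this gives $5\cdot81=405$ irreducible modules, which is the number found in \cite{AV}.

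\subsection{Type $E$}
For simply-laced $\g$, the number $a$ counts the positive roots of height divisible by $p$. For $L_{-3}(E_6)$, $L_{-4}(E_7)$ and $L_{-6}(E_8)$ we get $a=1$. So the self-extensions of the vacuum module give the Kleinian singularities of types $E_6$, $E_7$ and $E_8$.

The vertex algebra $L_{-24}(E_8)$ is also quasi-lisse \cite{ADS}. Here $p=6$, the orbit of $e$ is $E_8(a_7)$, $a=16$, and $Z$ is the symmetric group on five letters. The principal block therefore contains exactly seven irreducible ordinary modules. Its indecomposable projectives have Loewy length $33$, and the self-extension algebra of the vacuum module has Krull dimension $32$.

\end{document}
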